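\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}

\title{The Markov convexity exponent of a Carnot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
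We determine the exponents $p$ for which a Carnot group $\bG$ is Markov $p$-convex. Let $\kappa$ be the least integer such that $(\ad x)^\kappa w=0$ for all horizontal vectors $x,w$. We show that $\bG$ is Markov $p$-convex if and only if it carries a $p$-convex homogeneous norm, and that this happens if and only if $p\geq2\kappa$. This disproves Gartland's conjecture that the critical exponent is twice the step: there are Markov $8$-convex Carnot groups of every step. The proof rests on a new horizontally strictly convex norm of Hebisch--Sikora type. With the same norm we show that $2\kappa$ is the sharp exponent in Jones' traveling salesman inequality for curves in a non-abelian $\bG$. We also determine the Markov convexity of all graded groups and of all finitely generated groups of polynomial growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: motivation and main results}

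Following a rigidity theorem of Ribe, Bourgain \cite{Bou} proposed to rewrite the local theory of Banach spaces in terms of distances alone, so that its notions become available in spaces with no linear structure. For uniform convexity the resulting notion is \emph{Markov convexity} (see Definition \ref{def:markov}), which was introduced by Lee, Naor and Peres \cite{LNP}. By their work and that of Mendel and Naor \cite{MN}, a Banach space is Markov $p$-convex exactly when it has an equivalent norm with modulus of convexity of power type $p$. Markov $p$-convexity is a bi-Lipschitz invariant that passes to subsets, so it is an obstruction to embeddings.

Carnot groups are the non-commutative counterparts of finite-dimensional normed spaces, and their Markov convexity has been studied in a series of papers. Li \cite{Li14} showed that every Carnot group is Markov $p$-convex for some $p$. He then proved that the Heisenberg group is Markov $p$-convex if and only if $p\geq4$ \cite{Li16}; see \cite{NY} for the role of this fact in the Ribe program. The strongest general result is due to Gartland \cite{Gar}. He proved that a graded group of step $s$ is Markov $p$-convex for all $p\geq2s$, and that this is sharp for free Carnot groups, for jet groups, and for all Carnot groups of step at most three. He made two conjectures. The first is that $2s$ is the critical exponent of every Carnot group of step $s$. The second is that a graded group has the same Markov convexity as its largest Carnot subgroup.

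Our aim is to compute the critical exponent in all cases. For a non-trivial Carnot group $\bG$ with horizontal layer $V_1$ put
\[
\kappa(\bG)=\min\big\{k\geq1\,\big|\,(\ad x)^kw=0\ \text{ for all }x,w\in V_1\big\}.
\]
This number is at most the step. We call a homogeneous norm $N$ on $\bG$ \emph{$p$-convex} if there is $c>0$ such that
\begin{equation}\label{pconvex}
N(gh)^p+c\,N(g^{-1}h)^p\leq2^{p-1}\big(N(g)^p+N(h)^p\big)\qquad(g,h\in\bG).
\end{equation}
In a normed space this is uniform convexity of power type $p$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $\bG$ be a non-trivial Carnot group and $p>0$. The following are equivalent.
\begin{itemize}
\item[(i)] $\bG$ is Markov $p$-convex.
\item[(ii)] $\bG$ carries a $p$-convex homogeneous norm.
\item[(iii)] $p\geq2\kappa(\bG)$.
\end{itemize}
\end{theorem}

Lemma \ref{examples} provides a group of step $4$ with $\kappa=3$ and, for every $s\geq4$, a group of step $s$ with two generators and $\kappa=4$. Hence the first conjecture fails in every step $s\geq4$, and the critical exponent need not even grow with the step. The second conjecture is true for $p>1$, which is the only range in which a space with two points can be Markov $p$-convex.

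\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] For $p>1$, a graded group is Markov $p$-convex if and only if the Carnot subgroup generated by its first layer is.
\item[(b)] An infinite finitely generated group of polynomial growth with asymptotic cone $\bG$ is Markov $p$-convex in its word metric if and only if $p\geq2\kappa(\bG)$.
\end{itemize}
\end{corollary}

Our starting point is the work of Balogh, Titkos and Virosztek \cite{BTV} on isometries of Wasserstein spaces. They showed that the norm of Hebisch and Sikora \cite{HS} is \emph{horizontally strictly convex} in the sense of \cite{BFS}: its triangle inequality is an equality only along horizontal lines. In their proof the strict convexity of the Euclidean norm on $V_1$ absorbs the commutator terms, and the slack that remains measures the distance from horizontality. Related curvature inequalities appear in \cite{Li14,CLZ,Gar,Li22}. The Hebisch--Sikora norm itself is not $p$-convex for any $p<2s$. We keep the mechanism but change the unit ball, letting the shape of its section over a point $x\in V_1$ depend on $\ad x$. Below, $\pi$ is the projection onto $V_1$ and $\delta_t$ are the dilations.

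\begin{theorem}\label{norm}
Let $\bG$ be a non-trivial Carnot group and $\kappa=\kappa(\bG)$. There is a function $\vartheta\colon\bG\to[0,\infty)$, vanishing exactly on $V_1$, such that $N(q)=(|\pi q|^2+\vartheta(q)^2)^{1/2}$ is a horizontally strictly convex homogeneous norm with the following two properties. For $q_1,q_2\in\bG$ and $t\in(0,1)$,
\begin{equation}\label{star}
\begin{split}
N(\delta_tq_1\cdot\delta_{1-t}q_2)^2\leq{}&tN(q_1)^2+(1-t)N(q_2)^2\\
&-\frac{t(1-t)}2\big(\vartheta(q_1)^2+\vartheta(q_2)^2+|\pi q_1-\pi q_2|^2\big).
\end{split}
\end{equation}
There is $C>0$ such that for $x\in V_1$ and $q\in\bG$ with $|x|,N(q)\leq R$,
\begin{equation}\label{engel}
N(x^{-1}q)^\kappa\leq CR^{\kappa-1}\big(\vartheta(q)+|\pi q-x|\big).
\end{equation}
\end{theorem}

This norm also determines the exponent in the analyst's traveling salesman problem. Let $Q$ be the homogeneous dimension of $\bG$. For $\Gamma\subseteq\bG$ put
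\[
\beta_\Gamma(q,r)=\inf_\ell\sup_{z\in\Gamma\cap B(q,r)}\frac{d(z,\ell)}r,\qquad
J_p(\Gamma)=\int_0^\infty\!\!\int_\bG\beta_\Gamma(q,r)^p\,\dd q\,\frac{\dd r}{r^Q},
\]
where $\ell$ runs over the horizontal lines and $\sup\emptyset=0$. For rectifiable curves, the inequality $J_p(\Gamma)\leq C\cH^1(\Gamma)$ holds with $p=2$ in Euclidean spaces by Jones \cite{Jo} and Okikiolu \cite{Ok}, and with $p=4$ in the Heisenberg group by Li and Schul \cite{LS}. Chousionis, Li and Zimmerman \cite{CLZ} proved that in a Carnot group of step $s$ every rectifiable curve satisfies
\begin{equation}\label{CLZ}
J_{2s^2}(\Gamma)\leq C(\bG)\,\cH^1(\Gamma),
\end{equation}
and Li's theorem on stratified $\beta$-numbers \cite{Li22} lowers this exponent to $2s$.

\begin{theorem}\label{tsp}
Let $\bG$ be a non-abelian Carnot group and $p>0$. There is a constant $C$ with $J_p(\Gamma)\leq C\cH^1(\Gamma)$ for all compact connected sets $\Gamma\subseteq\bG$ if and only if $p\geq2\kappa(\bG)$.
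\end{theorem}

Section 2 contains the definitions and the examples. In Section 3 we deduce Theorem \ref{main} and Corollary \ref{cor} from Theorem \ref{norm}, which is proved independently in Section 4. Theorem \ref{tsp} is proved in Section 5.

\section{Preliminaries on Markov convexity and Carnot groups}

We write $a\lesssim b$ if $a\leq Cb$ with a constant depending only on the group and on $p$, and $a\approx b$ if $a\lesssim b\lesssim a$. Balls are closed.

Let $(Z_t)_{t\in\Z}$ be a Markov chain on a countable set $\Omega$. For $t_0\in\Z$ we denote by $\widetilde Z_t(t_0)$ the process that equals $Z_t$ for $t\leq t_0$ and afterwards evolves independently, with the same transition probabilities.

\begin{definition}\label{def:markov}
A metric space $(X,\varrho)$ is \emph{Markov $p$-convex} if there is $\Pi<\infty$ such that for every such chain and every $f\colon\Omega\to X$,
\begin{equation}\label{markov}
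\sum_{k=0}^\infty\sum_{t\in\Z}\frac{\E\,\varrho\big(f(Z_t),f(\widetilde Z_t(t-2^k))\big)^p}{2^{kp}}\leq\Pi^p\sum_{t\in\Z}\E\,\varrho\big(f(Z_{t-1}),f(Z_t)\big)^p.
\end{equation}
\end{definition}

If $X$ has two points, a chain with a single random jump shows that this forces $p>1$.

A \emph{graded group} $\bG$ is a connected and simply connected Lie group whose Lie algebra is $V_1\oplus\dots\oplus V_s$ with $[V_i,V_j]\subseteq V_{i+j}$, where $V_j=0$ for $j>s$. It is a \emph{Carnot group} of step $s$ if $V_1$ generates the Lie algebra and $V_s\neq0$. We identify $\bG$ with its Lie algebra through the exponential map, so that $0$ is the neutral element and $q^{-1}=-q$. We fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal, write $\pi_j$ for the projection onto $V_j$, and set $\pi=\pi_1$. The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{BCH}
q_1\cdots q_n=\sum_{i=1}^nq_i+\sum_{l=2}^s\ \sum_{i_1,\dots,i_l=1}^nc_{i_1\dots i_l}\,[q_{i_1},[q_{i_2},\dots,[q_{i_{l-1}},q_{i_l}]\dots]].
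\end{equation}
Each coefficient depends only on the relative order of its indices, so the coefficients are bounded independently of $n$.

The dilation $\delta_\lambda$ is the automorphism that multiplies $V_j$ by $\lambda^j$. A \emph{homogeneous norm} is a function $N\geq0$ which vanishes only at $0$ and satisfies $N(q^{-1})=N(q)$, $N(gh)\leq N(g)+N(h)$ and $N(\delta_\lambda q)=\lambda N(q)$. It induces the distance $d(g,h)=N(g^{-1}h)$. Every homogeneous norm is comparable to
\[
\|q\|=\max_j|\pi_jq|^{1/j}.
\]
Hence Markov $p$-convexity and the validity of $J_p\lesssim\cH^1$ do not depend on the choice of the norm. A ball of radius $r$ has Haar measure proportional to $r^Q$, where $Q=\sum_jj\dim V_j$. A \emph{horizontal line} is a curve $\ell(\tau)=q\cdot(\tau v)$ with $v\in V_1$ and $|v|=1$. A homogeneous norm is \emph{horizontally strictly convex} if $N(gh)=N(g)+N(h)$ with $g,h\neq0$ implies that $g$ and $h$ are proportional vectors of $V_1$.

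The unit ball of the Hebisch--Sikora norm is a small Euclidean ball. Suppose that $s\geq2$, take non-zero $x\in V_1$ and $y\in V_s$, and put $g=x+\varepsilon y$, $h=x-\varepsilon y$. For this norm $N(g)=N(h)=N(x)+O(\varepsilon^2)$, $N(gh)=2N(x)$, and $N(g^{-1}h)$ has order $\varepsilon^{1/s}$. So it violates \eqref{pconvex} for all $p<2s$. The next examples show how far $s$ can be from $\kappa$.

\begin{lemma}\label{examples}
There is a Carnot group of step $4$ with $\kappa=3$. For every $s\geq4$ there is a Carnot group of step $s$ with $\dim V_1=2$ and $\kappa=4$.
\end{lemma}

\begin{proof}
In the free nilpotent Lie algebra of step $4$ on three generators, $\dim V_4=18$. The vectors $(\ad x)^3w$ with $x,w\in V_1$ span the image of a linear map defined on the $30$-dimensional space $\mathrm{Sym}^3V_1\otimes V_1$. This map vanishes on the $15$-dimensional subspace spanned by the tensors $x^3\otimes x$. Its image is thus a proper subspace of $V_4$, and the quotient by it has step $4$ and $\kappa=3$.

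For the second claim we use a classical space of nilpotent matrices that cannot be triangularized; see \cite{MOR} for such spaces. Let $V_1$ be spanned by the $3\times3$ matrices $A=E_{12}+E_{23}$ and $B=E_{21}-E_{32}$, and let $V_{j+1}=[V_1,V_j]$. Since $[A,B]=\mathrm{diag}(1,-2,1)$, we have $(\ad[A,B])^2A=9A$. Therefore no $V_j$ is zero, and the external direct sum $V_1\oplus\dots\oplus V_s$, with the commutator truncated at degree $s$, defines a Carnot group of step $s$.

Every $x\in V_1$ has characteristic polynomial $\lambda^3$. Hence $x^3=0$ and $x^2$ has rank at most one. For $w\in V_1$, differentiating $\tr(x+\tau w)^3=0$ at $\tau=0$ gives $\tr(x^2w)=0$. It follows that
\[
(\ad x)^4w=6x^2wx^2=6\tr(x^2w)\,x^2=0.
\]
On the other hand $(\ad A)^3B=6E_{13}\neq0$.
\end{proof}

\section{Markov convexity of Carnot groups: Proof of Theorem \ref{main}}

The first lemma is the telescoping argument of Mendel and Naor \cite{MN}, which is also used in \cite{Li16,Gar}. We allow an error term, because it is needed for Corollary \ref{cor}.

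\begin{lemma}\label{telescope}
Let $p>1$, and let $\bG$ be a possibly trivial Carnot group with a $p$-convex homogeneous norm $N$ and induced distance $d$. Let $(X,\varrho)$ be a metric space, and let $\varphi\colon X\times X\to\bG$ satisfy $N(\varphi(a,b))\leq C\varrho(a,b)$. For a sequence $\mathbf a=(a_0,\dots,a_n)$ in $X$ put $\varphi(\mathbf a)=\varphi(a_0,a_1)\cdots\varphi(a_{n-1},a_n)$. Assume that there is $\varepsilon\in(0,1]$ such that for all $n$ and all such sequences $\mathbf a,\mathbf b$ with $a_0=b_0$,
\begin{equation}\label{transfer}
\varrho(a_n,b_n)\leq C\,d\big(\varphi(\mathbf a),\varphi(\mathbf b)\big)+CS^{1-\varepsilon}S_\infty^\varepsilon,
\end{equation}
where $S$ is the sum and $S_\infty$ the maximum of the $2n$ numbers $\varrho(a_{i-1},a_i)$, $\varrho(b_{i-1},b_i)$. Then $X$ is Markov $p$-convex.
\end{lemma}

\begin{proof}
Implicit constants may depend here on the constants in the hypotheses. Let $\Sigma$ be the sum on the right of \eqref{markov}. We may assume that it is finite. Put $g_{t,k}=\varphi(f(Z_{t-2^k}),\dots,f(Z_t))$, and define $\widetilde g_{t,k}$ in the same way from the process $\widetilde Z(t-2^k)$. Let
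\[
A_k=2^{-kp}\sum_t\E\,N(g_{t,k})^p,
\]
so that $A_0\lesssim\Sigma$. Since $g_{t-2^k,k}\,g_{t,k}=g_{t,k+1}$, inequality \eqref{pconvex} shows that $A_{k+1}\leq A_k$ and
\[
c\,2^{-kp}\sum_t\E\,d(g_{t-2^k,k},g_{t,k})^p\leq2^p(A_k-A_{k+1}).
\]
The pairs $(g_{t-2^k,k},g_{t,k})$ and $(g_{t-2^k,k},\widetilde g_{t,k})$ have the same law. By the triangle inequality and summation over $k$,
\[
\sum_k2^{-kp}\sum_t\E\,d(g_{t,k},\widetilde g_{t,k})^p\lesssim A_0\lesssim\Sigma.
\]
It remains to sum the last term of \eqref{transfer}, with $n=2^k$. By H\"older's inequality, $(S^{1-\varepsilon}S_\infty^\varepsilon)^p$ is at most $(2n)^{(p-1)(1-\varepsilon)}$ times the sum of the $p$-th powers of the $2n$ steps. The expectations of these sums add up over $t$ to $2n\Sigma$. So this term contributes at most a constant times $\sum_k2^{-k\varepsilon(p-1)}\Sigma$ to the left side of \eqref{markov}.
\end{proof}

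From now on $\bG$ is a non-trivial Carnot group, $\kappa=\kappa(\bG)$, and $d$ is induced by the norm of Theorem \ref{norm}, unless stated otherwise. In particular $\pi$ is $1$-Lipschitz and horizontal lines have unit speed. We also use the pseudo-distance
\[
\bar d(g,h)=\inf\{d(g,hv)\,|\,v\in V_{\kappa+1}\oplus\dots\oplus V_s\}\approx\max_{j\leq\kappa}|\pi_j(g^{-1}h)|^{1/j},
\]
which comes from the quotient of step $\kappa$. It satisfies $|\pi g-\pi h|\leq\bar d(g,h)\leq d(g,h)$.

The lower bounds come from a random curve that turns by a small angle at every scale. Such zigzags also underlie the embeddings of Laakso-type graphs in \cite{Li16,Gar}. We do not require different branches to meet again, and for this reason the construction works in every group.

Choose $x,w\in V_1$ with $(\ad x)^{\kappa-1}w\neq0$. After shrinking $w$ we may assume that $(\ad(x+\lambda w))^{\kappa-1}w\neq0$ for all $|\lambda|\leq1$. Let $M\geq4$ be a power of $2$, let $n$ be even, and put $K=n^2/2$, $T=M^K$. For $0\leq k<K$ divide $[0,T]$ into $M^k$ equal \emph{intervals of level $k$}. Attach to all these intervals independent uniform signs $\epsilon_I$.

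We define step functions $\lambda_k$ on $[0,T]$, starting from $\lambda_0=0$. On an interval $I$ of level $k$ the function $\lambda_k$ has a constant value $\lambda_I$. We call $I$ \emph{active} if $|\lambda_I|<1$. In that case we let $\lambda_{k+1}$ be $\lambda_I+\epsilon_I/n$ on the first half of $I$ and $\lambda_I-\epsilon_I/n$ on the second half. Otherwise $\lambda_{k+1}=\lambda_I$ on $I$. At each point, $(n\lambda_k)_k$ is a simple random walk stopped at $\pm n$. Hence $|\lambda_k|\leq1$ and
\begin{equation}\label{active}
\mathbb P(I\text{ is not active})\leq\E\lambda_I^2\leq K/n^2=1/2.
\end{equation}
Let $\gamma$ be the horizontal curve with $\gamma(0)=0$ whose velocity (left logarithmic derivative) is $x+\lambda_Kw$ on $[0,T]$ and $0$ elsewhere. For an active interval $I$ of level $k$, let $\gamma_I$ be the curve on $I$ that has the same initial point as $\gamma|_I$ and has velocity $x+\lambda_{k+1}w$. It consists of two horizontal segments, with velocities $y_I^\pm=x+(\lambda_I\pm1/n)w$ in the order given by $\epsilon_I$.

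\begin{lemma}\label{curve}
There are $c,C>0$, independent of $M$ and $n$, such that for all large $n$ and all active intervals $I$,
\begin{align}
\bar d(\gamma(u),\gamma_I(u))&\leq C|I|(nM)^{-1/\kappa}&&(u\in I),\label{close}\\
\bar d(\tau y_I^+,\tau y_I^-)&\geq c\,\tau\,n^{-1/\kappa}&&(\tau>0).\label{far}
\end{align}
\end{lemma}

\begin{proof}
Translate and rescale so that $I=[0,1]$ and both curves start at $0$. Their velocities $v$ and $v_I$ are bounded. The function $b(u)=\int_0^u(v-v_I)$ satisfies $|b|\leq\sum_{i\geq1}|w|M^{-i}/(2n)\lesssim1/(nM)$. The curve $\gamma\cdot(-b)$ has velocity $v-b'+O(|b|)=v_I+O(|b|)$. By Gronwall's inequality it stays within Euclidean distance $O(1/(nM))$ of $\gamma_I$, and so does $\gamma$. All these curves lie in a fixed bounded set, so $|\gamma_I(u)^{-1}\gamma(u)|\lesssim1/(nM)$. This gives \eqref{close}.

With $y=x+\lambda_Iw$, the formula for the differential of the exponential map gives
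\[
(y_I^-)^{-1}\cdot y_I^+=\frac2n\sum_{i\geq0}\frac{(-\ad y)^iw}{(i+1)!}+O(n^{-2}).
\]
By the choice of $x$ and $w$, the component in $V_\kappa$ has size $\gtrsim1/n$ for large $n$. Now \eqref{far} follows by dilation.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}

\step{1} We prove (iii)$\Longrightarrow$(ii). Let $p\geq2\kappa$ and let $N$ be the norm of Theorem \ref{norm}. For $g,h\in\bG$ put
\[
R^2=\tfrac12\big(N(g)^2+N(h)^2\big),\qquad\sigma^2=\vartheta(g)^2+\vartheta(h)^2+|\pi g-\pi h|^2.
\]
By \eqref{star} with $t=1/2$ we have $(N(gh)/2)^2\leq R^2-\sigma^2/8$. As $p\geq2$, it follows that
\[
\Big(\frac{N(gh)}2\Big)^p\leq R^p-\frac{R^{p-2}\sigma^2}8\leq\frac{N(g)^p+N(h)^p}2-\frac{R^{p-2}\sigma^2}8.
\]
Applying \eqref{engel} to the pairs $(\pi g,g)$ and $(\pi g,h)$ gives $d(g,h)^{2\kappa}\lesssim R^{2\kappa-2}\sigma^2$. Since $d(g,h)\leq2R$, we get $d(g,h)^p\lesssim R^{p-2}\sigma^2$, and \eqref{pconvex} follows.

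\step{2} We prove (ii)$\Longrightarrow$(i). Taking $h=0$ in \eqref{pconvex} shows that $p>1$. So Lemma \ref{telescope} applies, with $X=\bG$ and $\varphi(a,b)=a^{-1}b$.

\step{3} We prove (i)$\Longrightarrow$(iii). Let $Z_t$ consist of the time $t$ and of the signs of all intervals whose left endpoint is smaller than $t$. This is a Markov chain, and $\gamma(t)=f(Z_t)$ for a function $f$ with finitely many values. The sum on the right of \eqref{markov} is $\lesssim T$.

Fix an interval $I=[a,a+L]$ of some level and an integer $t\in(a+L/4,a+L/2]$. Note that $L$ is a power of $2$. Let $\gamma^*$ be the curve obtained from $\gamma$ by reversing the single sign $\epsilon_I$. This changes neither $\gamma(a)$ nor $\lambda_I$. If $I$ is active, Lemma \ref{curve} gives
\[
d(\gamma(t),\gamma^*(t))\geq\big(c/4-2CM^{-1/\kappa}\big)Ln^{-1/\kappa}\geq\frac c8\,Ln^{-1/\kappa},
\]
once $M$ is fixed large enough. The sign $\epsilon_I$ is not yet revealed at time $t-L$. So with $\widetilde\gamma(t)=f(\widetilde Z_t(t-L))$, the pairs $(\gamma(t),\widetilde\gamma(t))$ and $(\gamma^*(t),\widetilde\gamma(t))$ have the same law. By the triangle inequality and \eqref{active},
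\[
\E\,d(\gamma(t),\widetilde\gamma(t))^p\gtrsim L^pn^{-p/\kappa}.
\]
Each of the $K$ levels has its own value of $L$ and supplies $T/4$ such times $t$. Thus \eqref{markov} forces $\Pi^p\gtrsim n^{2-p/\kappa}$ for all large even $n$, and so $p\geq2\kappa$.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
(a) Let $X$ be a graded group and $\bH$ the subgroup generated by its first layer. Markov convexity passes from $X$ to its subset $\bH$. Conversely, let $\bH$ be Markov $p$-convex. Then it has a $p$-convex homogeneous norm, by Theorem \ref{main} or because it is trivial. We check \eqref{transfer} for $\varphi(a,b)=\pi(a^{-1}b)$.

The element $a_n^{-1}b_n$ is the product of the $2n$ increments $a_i^{-1}a_{i-1}$ and $b_{i-1}^{-1}b_i$. Expand it by \eqref{BCH} and split every factor into its layers. The terms containing only first-layer components add up to $\varphi(\mathbf a)^{-1}\varphi(\mathbf b)$. The components in $V_i$ of all the factors have total size $\lesssim S_\infty^{i-1}S$. Hence the remaining terms in $V_j$ have total size $\lesssim S_\infty S^{j-1}$. Taking $j$-th roots gives \eqref{transfer} with $\varepsilon=1/s$.

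(b) Let $(X,\varrho)$ be the group with its word metric. We use the following facts, which combine the theorems of Gromov \cite{Gro}, Guivarc'h \cite{Gui} and Pansu \cite{Pan}. There are a simply connected nilpotent Lie group, identified with its Lie algebra $V_1\oplus\dots\oplus V_s$, and a map $\iota$ from $X$ into it such that
\[
1+\varrho(a,b)\approx1+\|\iota(a)^{-1}\iota(b)\|.
\]
Here $V_j\oplus\dots\oplus V_s$ is the $j$-th term of the lower central series. Replacing the bracket on $V_i\times V_j$ by $\pi_{i+j}[\cdot,\cdot]$ gives a Carnot group $\bG$ on the same vector space. With a suitable homogeneous distance, $\bG$ is the pointed Gromov--Hausdorff limit of $(X,\varrho/m)$ as $m\to\infty$.

In particular, finite subsets of $\bG$ embed in $X$ with uniformly bounded distortion. The function $f$ in Step 3 has finitely many values, so $X$ is not Markov $p$-convex for $p<2\kappa(\bG)$.

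For $p\geq2\kappa(\bG)$, regard $\varphi(a,b)=\iota(a)^{-1}\iota(b)$ as an element of $\bG$. Since $\varrho$ is integer-valued, $\|\varphi(a,b)\|\lesssim\varrho(a,b)$, and in \eqref{transfer} we may assume that $S_\infty\geq1$. Apply \eqref{BCH} to the $2n$ increments in each of the two group laws. In $V_j$ the two results differ only by brackets whose entries have total degree less than $j$. These have total size $\lesssim S^{j-1}$. So \eqref{transfer} holds with $\varepsilon=1/s$, and Lemma \ref{telescope} applies.\qed

\section{A horizontally strictly convex norm: Proof of Theorem \ref{norm}}

If $s=1$ we take $\vartheta=0$, so let $s\geq2$. We sort brackets by the number of entries that differ from a given horizontal vector. Such a count is familiar from control systems with drift, see \cite{Sus}.

For $x\in V_1$ and $1\leq m\leq j\leq s$, consider all Lie monomials of length $j$, bracketed in any way, in which $j-m$ entries are equal to $x$ and the other $m$ entries, called \emph{free}, are arbitrary vectors of the unit ball of $V_1$. Let $K_{j,m}(x)\subseteq V_j$ be their convex hull. This set is compact, convex and symmetric. With the convention $K_{1,0}(x)=\{x\}$, the bracket of an element of $K_{j,m}(x)$ and an element of $K_{j',m'}(x)$ lies in $K_{j+j',m+m'}(x)$ or is zero.

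\begin{lemma}\label{vanish}
If $j>\kappa m$, then $K_{j,m}(x)=\{0\}$.
\end{lemma}

\begin{proof}
Since $\ad x$ is a derivation, induction on the length shows that a monomial with free entries $w_1,\dots,w_m$ is a linear combination of brackets of $m$ elements $(\ad x)^{k_i}w_i$ with $\sum k_i=j-m$. If $j>\kappa m$, then some $k_i$ is at least $\kappa$.
\end{proof}

Let $C_1=1$, and let $C_2,\dots,C_s\geq1$ be constants to be chosen in Lemma \ref{key}. Sums of sets are Minkowski sums. Define
\[
\theta(q)=\min\Big\{a\geq0\ \Big|\ \pi_jq\in C_j\sum_{m=1}^ja^mK_{j,m}(\pi q)\ \text{ for }j=2,\dots,s\Big\}.
\]
These compact sets increase with $a$, and $K_{j,j}(\pi q)$ is a neighbourhood of $0$ in $V_j$ that does not depend on $q$. So the minimum exists, $\theta$ is bounded on bounded sets, and $\theta$ vanishes exactly on $V_1$. From $K_{j,m}(\lambda x)=|\lambda|^{j-m}K_{j,m}(x)$ we get
\[
\theta(\delta_\lambda q)=\lambda\theta(q),\qquad\theta(q^{-1})=\theta(q).
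\]

We need to describe $q$ relative to a horizontal vector other than $\pi q$. We claim that if $\pi q=tx+u$ with $x,u\in V_1$ and $t\in[0,1]$, then
\begin{equation}\label{expand}
q-tx\in\sum_{j=1}^s\sum_{m=1}^jC_j\,t^{j-m}\big(\theta(q)+s|u|\big)^mK_{j,m}(x),
\end{equation}
where $0^0=1$. This is clear in the first layer. In the other layers, multilinearity gives
\[
K_{j,l}(tx+u)\subseteq\sum_{i=0}^{j-l}\binom{j-l}i\,t^{j-l-i}|u|^iK_{j,l+i}(x).
\]
The binomial coefficient is at most $s^i$. Collecting the terms with $l+i=m$ and using $\sum_{i<m}\theta(q)^{m-i}(s|u|)^i\leq(\theta(q)+s|u|)^m$ proves \eqref{expand}.

The next lemma is the main estimate. It uses the norm $\nu(a,b)=(a^2+b^2+ab/2)^{1/2}$ on $\R^2$.

\begin{lemma}\label{key}
The constants $C_j$ can be chosen so that for all $g,h\in\bG$ and $t\in[0,1]$,
\[
\theta(gh)\leq\nu\big(\theta(g),\theta(h)\big)+2s\,|\pi g-t\pi(gh)|.
\]
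\end{lemma}

\begin{proof}
Put $x=\pi(gh)$ and $u=\pi g-tx$, so that $\pi h=(1-t)x-u$. Let $a=\theta(g)+s|u|$ and $b=\theta(h)+s|u|$. Since $\nu(1,1)\leq2$, it suffices to show that $\theta(gh)\leq\nu(a,b)$. Write $K_{j,m}=K_{j,m}(x)$. By \eqref{expand},
\begin{align*}
g&=tx+\sum_{j,m}g_{j,m},&g_{j,m}&\in C_j\,t^{j-m}a^mK_{j,m},\\
h&=(1-t)x+\sum_{j,m}h_{j,m},&h_{j,m}&\in C_j(1-t)^{j-m}b^mK_{j,m}.
\end{align*}
By \eqref{BCH}, $gh-g-h$ is a fixed linear combination of brackets, each containing both $g$ and $h$. Substitute the two decompositions and expand. The terms without free entries vanish. Every other term belongs to a set
\[
A\,t^{i}a^{l}(1-t)^{i'}b^{l'}K_{j,m},\qquad l+l'=m\geq1,\quad i+i'=j-m,\quad i+l\geq1,\quad i'+l'\geq1.
\]
A bracket has at least two entries, so the constant $A$ depends only on $C_1,\dots,C_{j-1}$. Put $\eta=2^{-s}$. We choose $C_2,\dots,C_s$ successively, so that the constants $A$ of all the terms in $V_j$ add up to at most $\eta C_j$.

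There are three kinds of terms.
\begin{itemize}
\item If $l'=0$, then $i'\geq1$. So $j>m$, and $t^ia^l(1-t)^{i'}b^{l'}\leq(1-t)a^m$.
\item If $l=0$, then likewise $j>m$, and the product is at most $tb^m$.
\item If $l,l'\geq1$, then $m\geq2$, and the product is at most $ab(a+b)^{m-2}$.
\end{itemize}
We now add $g_{j,m}+h_{j,m}$. When $j>m$ we have $t^{j-m}\leq t$ and $(1-t)^{j-m}\leq1-t$, which leaves room for the terms of the first two kinds. So for $j\geq2$ we obtain $\pi_j(gh)\in C_j\sum_mc_mK_{j,m}$, where
\begin{align*}
c_1&=ta+(1-t)b+\eta\big((1-t)a+tb\big)\leq\max\{a+\eta b,\ b+\eta a\},\\
c_m&=a^m+b^m+\eta\,ab(a+b)^{m-2}\qquad(m\geq2).
\end{align*}
As $\eta\leq1/4$, we have $c_1\leq\nu(a,b)$. For $m\geq2$ we use $\nu(a,b)\geq\max\{a,b\}\geq(a+b)/2$ to get
\[
\nu(a,b)^m=\nu(a,b)^{m-2}\Big(a^2+b^2+\frac{ab}2\Big)\geq a^m+b^m+2^{1-m}ab(a+b)^{m-2}\geq c_m.
\]
Hence $\theta(gh)\leq\nu(a,b)$.
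\end{proof}

\noindent\textbf{Proof of Theorem \ref{norm}.}
Put $\vartheta=\theta/(10s)$. Lemma \ref{key} becomes
\begin{equation}\label{sub}
\vartheta(gh)\leq\nu\big(\vartheta(g),\vartheta(h)\big)+\tfrac15|\pi g-t\pi(gh)|\qquad(t\in[0,1]).
\end{equation}

\step{1} We prove \eqref{star}. As in \cite[Section 4]{BTV}, we estimate the horizontal and the vertical part separately and let the first pay for the second. Write $x_i=\pi q_i$, $\vartheta_i=\vartheta(q_i)$, $\Delta=|x_1-x_2|$ and $\omega=t(1-t)$. For $g=\delta_tq_1$ and $h=\delta_{1-t}q_2$ we have $|\pi g-t\pi(gh)|=\omega\Delta$. The number $\nu_0=\nu(t\vartheta_1,(1-t)\vartheta_2)$ satisfies $\nu_0\leq\vartheta_1+\vartheta_2$ and
\[
\nu_0^2=t^2\vartheta_1^2+(1-t)^2\vartheta_2^2+\tfrac12\omega\vartheta_1\vartheta_2\leq t\vartheta_1^2+(1-t)\vartheta_2^2-\tfrac34\omega(\vartheta_1^2+\vartheta_2^2).
\]
We square \eqref{sub} and use $\frac25\vartheta_i\Delta\leq\frac14\vartheta_i^2+\frac4{25}\Delta^2$. This gives
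\[
\vartheta(gh)^2\leq t\vartheta_1^2+(1-t)\vartheta_2^2-\tfrac12\omega(\vartheta_1^2+\vartheta_2^2)+\tfrac9{25}\omega\Delta^2.
\]
Adding the Euclidean identity $|\pi(gh)|^2=t|x_1|^2+(1-t)|x_2|^2-\omega\Delta^2$ proves \eqref{star}.

\step{2} The function $N$ is symmetric and homogeneous, and vanishes only at $0$. Given $g,h\neq0$, apply \eqref{star} with
\[
q_1=\delta_{1/N(g)}g,\qquad q_2=\delta_{1/N(h)}h,\qquad t=\frac{N(g)}{N(g)+N(h)}.
\]
We obtain $N(gh)\leq N(g)+N(h)$. Equality forces $\vartheta(q_1)=\vartheta(q_2)=0$ and $\pi q_1=\pi q_2$, that is, $q_1=q_2\in V_1$. So $N$ is a horizontally strictly convex homogeneous norm.

\step{3} We prove \eqref{engel}. By homogeneity let $R=1$, so that $\sigma=\vartheta(q)+|\pi q-x|\leq3$. Insert \eqref{expand}, with $t=1$, into formula \eqref{BCH} for $(-x)\cdot q$. The terms without free entries cancel or vanish. Hence
\[
\pi_j(x^{-1}q)\in C\sum_{m=1}^j\sigma^mK_{j,m}(x)\qquad(1\leq j\leq s).
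\]
The sets $K_{j,m}(x)$ are uniformly bounded for $|x|\leq1$, and by Lemma \ref{vanish} only those with $m\geq j/\kappa$ are non-zero. Therefore $|\pi_j(x^{-1}q)|\lesssim\sigma^{j/\kappa}$ for all $j$, and so $N(x^{-1}q)\lesssim\sigma^{1/\kappa}$.\qed

\section{The traveling salesman exponent: Proof of Theorem \ref{tsp}}

We keep the norm of Theorem \ref{norm}. For a unit vector $x\in V_1$ we measure the deviation of $g\in\bG$ from the ray $\R_+x$ in two ways:
\[
e_x(g)=N(g)-\langle x,\pi g\rangle,\qquad F_x(g)=\big(\vartheta(g)^2+\dist(\pi g,\R_+x)^2\big)^{1/2}.
\]
The function $e_x$ is non-negative and subadditive. Moreover,
\begin{equation}\label{F}
F_x(g)^2=N(g)^2-\langle x,\pi g\rangle_+^2\leq2N(g)e_x(g),\qquad F_x(gh)\lesssim F_x(g)+F_x(h).
\end{equation}
For the last inequality, let $ax$ and $bx$ be the points of the ray nearest to $\pi g$ and $\pi h$, and apply \eqref{sub} with $t(a+b)=a$.

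Steps 1--4 below prove the inequality for $p\geq2\kappa$, and Step 5 shows that it fails for smaller $p$. Summing the excess of the triangle inequality over finitely many filtrations of the curve is a standard device, see \cite{Ok,Sch,LS,CLZ}.

\medskip
\noindent\textbf{Proof of Theorem \ref{tsp}.}
Let $p\geq2\kappa$. We may assume that $\diam\Gamma=1$ and $\cH^1(\Gamma)<\infty$. Then $\cH^1(\Gamma)\geq1$, and $\Gamma$ is the image of a closed curve $\gamma$ of length at most $2\cH^1(\Gamma)$, see \cite{AO}. The \emph{size} of a parameter arc is the diameter of its image. For $u\leq u'$ in an arc we write $g_{uu'}=\gamma(u)^{-1}\gamma(u')$. Let $r_k=D^{-k}$, where $D\geq1000$ is fixed at the end of Step 2. Until then the implicit constants do not depend on $D$.

\step{1} An arc of size at least $r$ can be cut into consecutive arcs of size $r$, followed by a remainder of smaller size. By merging the remainder with the last one, two or three pieces, we get arcs of size in $[r,4r]$ and can adjust their number modulo $3$. In this way we cut the parameter circle into arcs of level $1$, with sizes in $[r_1,4r_1]$, whose number is divisible by $3$. We then cut each arc of level $k$ into arcs of level $k+1$, with sizes in $[r_{k+1},4r_{k+1}]$, whose number is $1$ modulo $3$. Colour the division points of each level cyclically with three colours. By the choice of residues, this can be done so that a point keeps its colour at all later levels.

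A \emph{window} $W$ of level $k$ is a union of three consecutive arcs of level $k$. Put $r_W=r_k$, and let $g_W$ be the increment of $\gamma$ between the endpoints of $W$. The size of $W$ lies in $[r_W,12r_W]$. Its endpoints have the same colour, so $W$ is partitioned into windows of level $k+1$, which we call its children. Define
\[
E(W)=\sum_{W'\text{ child of }W}N(g_{W'})-N(g_W)\geq0,\qquad
\Phi(W)=\frac1{r_W}\min_{|x|=1}\ \sup_{u\leq u'\text{ in }W}F_x(g_{uu'}).
\]
Then $\Phi(W)\leq12$. For each colour the sum of the numbers $E(W)$ telescopes, so
\begin{equation}\label{excess}
\sum_WE(W)\lesssim\cH^1(\Gamma).
\end{equation}
If $\Phi(W)\leq1/10$ and $x$ attains the minimum, then
\begin{equation}\label{progress}
\langle x,\pi g_{uu'}\rangle\geq r_W/2\quad\text{for every arc }[u,u']\subseteq W\text{ of size at least }r_W.
\end{equation}
Indeed, such an arc contains points $v\leq v'$ with $N(g_{vv'})\geq r_W$. By \eqref{F}, the piece $[v,v']$ contributes at least $9r_W/10$ to the scalar product, and each of the other two pieces contributes at least $-r_W/10$.

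\step{2} We show that
\begin{equation}\label{recursion}
\Phi(W)\leq C\Big(\frac{E(W)}{r_W}\Big)^{1/2}+\frac CD\max_{W'\text{ child of }W}\Phi(W').
\end{equation}
Write $r=r_W$, $r'=r/D$ and $E=E(W)$. We may assume that $E\leq r/100$. The images of the endpoints of the children form a polygon. Its length is $N(g_W)+E\geq r-24r'$, and its edges have length at most $12r'$. So some vertex splits it into two parts of length at least $2r/5$. Accordingly $g_W=g_1g_2$, with
\[
r/3\leq N(g_i)\leq12r,\qquad N(g_1)+N(g_2)-N(g_W)\leq E.
\]
Apply \eqref{star} to $q_i=\delta_{1/N(g_i)}g_i$ and $t=N(g_1)/(N(g_1)+N(g_2))$. It gives
\[
\vartheta(q_1)^2+\vartheta(q_2)^2+|\pi q_1-\pi q_2|^2\lesssim E/r,
\]
and then \eqref{sub} gives $\vartheta(g_W)^2\lesssim rE$. Choose a unit vector $x$ with $\langle x,\pi g_W\rangle=|\pi g_W|$. Then $e_x(g_W)\leq\vartheta(g_W)^2/N(g_W)\lesssim E$, and so
\[
\sum_{W'}e_x(g_{W'})=E+e_x(g_W)\lesssim E.
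\]
By subadditivity of $e_x$ and \eqref{F}, we get $F_x(g_{uu'})\lesssim(rE)^{1/2}$ whenever $u\leq u'$ are endpoints of children.

Next let $u\leq u'$ lie in one child $W'$. We claim that
\[
F_x(g_{uu'})\lesssim r'\Phi(W')+(rE)^{1/2}.
\]
If $\Phi(W')>1/10$, this follows from $F_x(g_{uu'})\leq12r'$. Otherwise let $x'$ attain the minimum for $W'$. By \eqref{progress} the vector $\pi g_{W'}$ has length at least $r'/2$. It lies within $r'\Phi(W')$ of $\R_+x'$ and within $C(rE)^{1/2}$ of $\R_+x$. Hence $r'|x-x'|\lesssim r'\Phi(W')+(rE)^{1/2}$. The claim now follows from $F_x(g)\leq F_{x'}(g)+|\pi g|\,|x-x'|$.

Every increment in $W$ is a product of at most three increments of the two types just treated. So \eqref{recursion} follows from \eqref{F}.

Now fix $D$ so large that $C/D\leq D^{-3/4}$. Let $E_i(W)$ be the sum of $E$ over the descendants of $W$ that lie $i$ levels below it. Since $\Phi$ is bounded, iterating \eqref{recursion} gives $\Phi(W)r_W^{1/2}\lesssim\sum_{i\geq0}D^{-i/4}E_i(W)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{excess},
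\begin{equation}\label{square}
\sum_W\Phi(W)^2r_W\lesssim\cH^1(\Gamma).
\end{equation}

\step{3} Let $Y_k$ be a maximal $(r_k/100)$-separated subset of $\Gamma$. A ball that meets $\Gamma$ and has radius in $[r_{k+1}/100,r_k/100]$ is contained in $B(z,r_k/10)$ for some $z\in Y_k$. Radii above $r_1/100$ contribute $O(1)$ to $J_p(\Gamma)$, because $\beta_\Gamma(q,r)\leq\min\{1,1/r\}$ and $p>1$. Therefore
\begin{equation}\label{discrete}
J_p(\Gamma)\lesssim1+\sum_{k\geq1}\sum_{z\in Y_k}\beta_\Gamma(z,r_k/10)^p\,r_k.
\end{equation}
Fix $k$ and $z=\gamma(u_0)\in Y_k$, and put $r=r_k$. Choose a window $W$ of level $k$ whose middle arc contains $u_0$. Each window is chosen boundedly many times, since $\bG$ is doubling. Call $(k,z)$ \emph{good} if $\beta_\Gamma(z,r/10)^p\leq C'\Phi(W)^2$, where $C'$ is a large constant. By \eqref{square}, the good pairs contribute $\lesssim\cH^1(\Gamma)$ to \eqref{discrete}.

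Suppose that $(k,z)$ is not good. Then $\Phi(W)\leq1/10$. Let $x$ attain the minimum for $W$, and put $\ell(\tau)=z\cdot(\tau x)$ and $\tau(u)=\langle x,\pi(z^{-1}\gamma(u))\rangle$. By \eqref{engel} and the symmetry of $\vartheta$,
\[
d\big(\gamma(u),\ell(\tau(u))\big)\leq\rho_0:=Cr\,\Phi(W)^{1/\kappa}\qquad(u\in W).
\]
The function $\tau(u)$ is continuous, and by \eqref{progress} its range contains $[-r/2,r/2]$. So every point of $\ell([-r/2,r/2])$ lies within $\rho_0$ of $\Gamma$.

Let $q\in\Gamma\cap B(z,r/10)$ maximize $\rho=d(q,\ell)$, and let $\ell(\tau_0)$ be a nearest point to $q$. Then $\rho\leq r/10$, $|\tau_0|\leq r/5$ and $\beta_\Gamma(z,r/10)\leq10\rho/r$. In particular $\rho>0$.

There is $c_0=c_0(\bG)\in(0,1)$ such that no horizontal line passes within $2c_0\rho$ of all points of $\{q\}\cup\ell([\tau_0-\rho,\tau_0+\rho])$. This follows by compactness after normalizing $\rho=1$ and $\ell(\tau_0)=0$, because a horizontal line containing the segment coincides with $\ell$ and so misses $q$.

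If $\rho_0\geq c_0\rho$, then $\beta_\Gamma(z,r/10)^p\lesssim\Phi(W)^{p/\kappa}\leq\Phi(W)^2$, which is excluded when $C'$ is large. Thus $\rho_0<c_0\rho$. So $\Gamma\cap B(q,3\rho)$ contains $q$ and comes within $c_0\rho$ of every point of the segment. We conclude that
\[
\beta_\Gamma(q,3\rho)\geq c_0/3.
\]

\step{4} We sum over the pairs that are not good. For such a pair, $\beta_\Gamma\geq c_0/8$ on the set $U_{k,z}=B(q,\rho)\times[4\rho,8\rho]$. This set has measure $\approx\rho$ with respect to $\dd q'\,\dd R/R^Q$. Hence
\[
\beta_\Gamma(z,r_k/10)^p\,r_k\lesssim\rho\Big(\frac\rho{r_k}\Big)^{p-1}\lesssim\iint_{U_{k,z}}\Big(\frac R{r_k}\Big)^{p-1}\beta_\Gamma(q',R)^{2s^2}\,\dd q'\,\frac{\dd R}{R^Q}.
\]
For each $k$, a point $(q',R)$ belongs to boundedly many of the sets $U_{k,z}$, and to none unless $R\leq r_k$. Summing the geometric series in $k$ shows that these pairs contribute $\lesssim J_{2s^2}(\Gamma)$ to \eqref{discrete}. By \eqref{CLZ}, we obtain $J_p(\Gamma)\lesssim\cH^1(\Gamma)$.

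\step{5} For the converse, let $\gamma$ be the random curve of Section 3, with the notation used there, and let $\Gamma=\gamma([0,T])$. Then $\cH^1(\Gamma)\lesssim T$. Since $\bG$ is non-abelian, $\kappa\geq2$. Thus $x$ and $w$ are linearly independent, and $d(\gamma(u),\gamma(u'))\approx|u-u'|$ on $[0,T]$.

Let $I$ be active, and rescale so that $|I|=1$. Suppose that $\gamma(I)$ lies within $\rho$ of a horizontal line $\ell(\tau)=q_0\cdot(\tau v)$. By \eqref{close}, $\gamma_I(I)$ lies within $\bar d$-distance $\rho'=\rho+C(nM)^{-1/\kappa}$ of $\ell$. Put $P(q)=\ell(\langle v,\pi q-\pi q_0\rangle)$, so that $\bar d(q,P(q))\leq2\bar d(q,\ell)$. Let $o$ be the corner of $\gamma_I$, and let $\ell_\pm(\tau)=o\cdot(\tau y_I^\pm)$.

For $j\leq\kappa$, the function $\tau\mapsto\pi_j\big(P(\ell_\pm(\tau))^{-1}\ell_\pm(\tau)\big)$ is a polynomial of degree at most $s$. It is $O(\rho'^j)$ on one half of $[-1/2,1/2]$, and hence on all of it. Also $d\big(P(\ell_+(1/2)),P(\ell_-(1/2))\big)\lesssim1/n$. Together with \eqref{far} this gives
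\[
n^{-1/\kappa}\lesssim\bar d\big(\ell_+(1/2),\ell_-(1/2)\big)\lesssim\rho+(nM)^{-1/\kappa}+1/n.
\]
For a large fixed $M$ and all large $n$ it follows that $\rho\gtrsim n^{-1/\kappa}$.

Return to the original scale, and let $u_I$ be the midpoint of $I$. For a small constant $c$ and a large constant $A$, we have shown that $\beta_\Gamma\gtrsim n^{-1/\kappa}$ on $B(\gamma(u_I),c|I|)\times[A|I|,2A|I|]$ for every active $I$. These sets are pairwise disjoint and have measure $\approx|I|$. By \eqref{active}, for some choice of signs the lengths of the active intervals add up to at least $KT/2$. For that choice
\[
J_p(\Gamma)\gtrsim n^{2-p/\kappa}\,T\gtrsim n^{2-p/\kappa}\,\cH^1(\Gamma).
\]
If $p<2\kappa$, the factor $n^{2-p/\kappa}$ is unbounded.\qed

\end{document}
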